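# The Chow ring of a reductive group and the centralizer of a principal nilpotent element

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group over $\mathbf Z$ and let $e$ be a principal nilpotent element of its Lie algebra. We show that the Chow ring of $G$, as a Hopf algebra over $\mathbf Z$, is the coordinate ring of the centralizer of $e$ in the opposite maximal unipotent subgroup. This determines the degree of the Springer map in every characteristic. It also produces, in characteristic $0$, torsors with maximal $J$-invariant which split over extensions of small degree.

## Introduction

**0.1.** Let $G$ be a split connected reductive group scheme over $\mathbf Z$, with split maximal torus $T$, opposite Borel subgroups $B=TU$, $B^-=TU^-$ and Weyl group $W$. Let $CH^*(G)$ be the Chow ring of $G_F$, where $F$ is a field. It is independent of $F$, and the group law makes it a graded Hopf algebra. Grothendieck [G58] showed that it is a quotient of $CH^*(G/B)$ which is finite in positive degrees. The problem of finding its generators, relations and coproduct has since been treated one group at a time. In this paper we solve it for all $G$ at once.

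Let $e$ be the sum of the simple root vectors in the Lie algebra of $G$. Let $Z\subset U^-$ be the closed subgroup scheme given by
$$Z(R)=\{u\in U^-(R);\ \mathrm{Ad}(u)e=e\}.$$
It is trivial in characteristic $0$ and at almost all primes. We show in 1.8 that the remaining primes carry the whole Chow ring:

(a) *There is a canonical isomorphism of graded Hopf algebras $\mathcal O(Z)\cong CH^*(G)$ over $\mathbf Z$.*

Thus $CH^*(G)$ has one generator for each positive root. The relations are the components of $\mathrm{Ad}(u)e-e$, and the coproduct is the multiplication of $U^-$.

**0.2.** For a prime $p$ let $d_p=\dim CH^*(G)/p$. By definition, $p$ is a torsion prime of $G$ if $d_p>1$. The Springer map onto the nilpotent variety is known to be birational in very good characteristic. In 2.3 we settle all the other cases:

(a) *In characteristic $p$ the Springer map is generically purely inseparable of degree $d_p$.*

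In 4.5 we use $Z$ to build torsors in characteristic $p$, and then lift them:

(b) *Let $p^a$ be the least power of $p$ which is at least the Coxeter number. Over some field of characteristic $0$ there is a $G$-torsor which has maximal $J$-invariant at $p$ and is split by an extension of degree dividing $p^a$.*

For $SO_{2m+1}$ and $p=2$ this degree is less than $4m$, whereas a generic torsor needs degree $2^m$.

**0.3.** The rings $CH^*(G)/p$ for simple $G$ were tabulated by Kac [K85]. Integral presentations for individual simple groups were found in [M74], [KN07], [DZ15]. The coproducts modulo $p$ were obtained from topological calculations such as [IKT76]; they govern the motives of twisted flag varieties [PS21].

Over $\mathbf C$, the zero scheme of $e$ on $G/B$ is the spectrum of $H^*(G/B,\mathbf C)$ by Akyildiz and Carrell [AC87]. The equivariant version is due to Brion and Carrell [BC04]. Our 1.7 is an integral form of these theorems, with a different proof. The integral form is essential here, since $CH^*(G)\otimes\mathbf C=\mathbf C$.

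Springer [S66] computed the elementary divisors of $\mathrm{ad}(e)$ type by type. Yun and Zhu [YZ11] related the centralizer of a principal nilpotent element in $B$ to the homology of the affine Grassmannian of the dual group. Cotner [C26] studied the non-reduced centralizers caused by inseparable central isogenies. The filtration used in 4.3 is that of Carrell and Lieberman [CL73].

The proofs of 0.1(a) and 0.2(b) do not use the classification. The proof of 0.2(a) quotes a theorem of Keny which does. We do not describe the Steenrod operations in terms of $Z$, and we do not claim that the bound in 0.2(b) is optimal.

**0.4. Notation.** We write $\mathfrak g,\mathfrak t,\mathfrak b,\mathfrak b^-,\mathfrak n$ for the Lie algebras of $G,T,B,B^-,U$, and $\mathfrak g=\bigoplus_i\mathfrak g_i$ for the grading by height. Let $\Phi^+$ be the set of positive roots, $\nu=|\Phi^+|$, and let $\alpha_i$ $(i\in I)$ be the simple roots, with reflections $s_i$.

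For $\beta\in\Phi^+$ let $x_{-\beta}:\mathbf G_a\to U^-$ be the root subgroup, with tangent vector $f_\beta$. We normalize so that $e=\sum e_i$ and $[e_i,f_{\alpha_i}]=\alpha_i^\vee$. Writing $u=\prod x_{-\beta}(y_\beta)$ in a fixed order gives coordinates $y_\beta$ on $U^-$, and we set $\deg y_\beta=\mathrm{ht}(\beta)$.

Let $X$ be the character group of $T$. Let $S=\mathrm{Sym}(X)=\mathcal O(\mathfrak t)$, with $X$ in degree $1$, and let $Q$ be the fraction field of $S$. Let $\mathcal B=G/B$, with line bundles $L_\lambda=G\times^B\lambda$ for $\lambda\in X$.

## 1. Construction of the isomorphism

**1.1.** An element $u\in U^-(R)$ preserves each $\mathfrak g_{\le i}\otimes R$ and acts trivially on the successive quotients. Hence

(a) $\mathrm{Ad}(u)(e+\mathfrak b^-)=e+\mathfrak b^-$.

Let $\Gamma\subset\mathfrak t\times U^-\times\mathfrak t$ be the closed subscheme of triples $(h,u,h')$ such that
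$$\mathrm{Ad}(u)(e+h')=e+h.$$
It is a groupoid over $\mathfrak t$, with product $(h,u,h')(h',u',h'')=(h,uu',h'')$. The equations $h=h'=0$ cut out $Z$.

Let $A=\mathcal O(\Gamma)$. The degrees in 0.4 make $A$ a graded ring, and we view it as an $S$-algebra through $h$. Let $\mathcal Z\subset\mathfrak t\times\mathcal B$ be the closed subscheme of pairs $(h,gB)$ such that $\mathrm{Ad}(g^{-1})(e+h)\in\mathfrak b$.

**Lemma 1.2.** *The map $(h,u,h')\mapsto(h,uB)$ is an isomorphism $\Gamma\to\mathcal Z$. The $S$-module $A$ is graded free of finite rank. If $k$ is a field and $S\to k$ kills $X$, then the socle of $A\otimes_Sk$ is its component of degree $\nu$, which is one-dimensional.*

Let $(h,gB)$ be a geometric point of $\mathcal Z$. We may take $g=u\dot w$ with $u\in U^-$, $w\in W$. By 1.1(a), the element $\mathrm{Ad}(u^{-1})(e+h)$ has a nonzero component in every simple root space. It lies in $\mathrm{Ad}(\dot w)\mathfrak b$, so $w\Phi^+$ contains all the simple roots, and $w=1$.

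Thus $\mathcal Z$ lies in the open subscheme $\mathfrak t\times U^-B/B$. There its defining condition reads
$$\mathrm{Ad}(u^{-1})(e+h)\in(e+\mathfrak b^-)\cap\mathfrak b=e+\mathfrak t.$$
This proves the first assertion. It also shows that

(a) $A=S[y_\beta]/(F_\beta;\ \beta\in\Phi^+)$,

where $F_\beta$ is the coefficient of $f_\beta$ in $\mathrm{Ad}(u^{-1})(e+h)$. The polynomial $F_\beta$ is homogeneous of degree $\mathrm{ht}(\beta)+1$.

The scheme $\Gamma$ is both affine and proper over $\mathfrak t$, hence finite. By (a) it is cut out by $\nu$ equations in $\nu$ variables. So it is a relative complete intersection, and in particular flat. Being graded, $A$ is therefore free. Finally $A\otimes_Sk$ is a graded Artinian complete intersection. Its socle is its top component, which is a line in degree $\sum\deg F_\beta-\sum\deg y_\beta=\nu$. ∎

**1.3.** In this subsection $h\in\mathfrak t(Q)$ is the generic point. No root vanishes on $h$, so $e+h=\mathrm{Ad}(v)h$ for some $v\in U(Q)$. The fibre of $\mathcal Z$ over $h$ is therefore reduced, and consists of the $|W|$ rational points $v\dot wB$. At a point $gB$ of this fibre, $h'$ is the image of $\mathrm{Ad}(g^{-1})(e+h)$ in $\mathfrak b/\mathfrak n=\mathfrak t$. At $v\dot wB$ this is $w^{-1}h$.

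We see that $A$ has rank $|W|$, and that for each $w\in W$ there is a unique point of $\Gamma(Q)$ of the form
$$\gamma_w=(h,u_w,w^{-1}h).$$
For $f\in A$ we set $f(w)=f(\gamma_w)$. Since $A$ is free over $S$, this embeds $A$ in the ring $\mathrm{Fun}(W,Q)$ of functions $W\to Q$. By the uniqueness of $\gamma_w$, if $f$ is homogeneous of degree $j$ then so is each $f(w)$. For $\lambda\in X$ we have

(a) $\lambda(h')(w)=w\lambda$.

Applying the automorphism $w$ of $Q$ to $\gamma_{w'}$ gives a point $w(\gamma_{w'})$ with first coordinate $w^{-1}h$. By uniqueness again,

(b) $\gamma_w\cdot w(\gamma_{w'})=\gamma_{ww'}$.

**1.4.** Let $A'=CH_T^*(\mathcal B)$, taken over any field. We recall some facts from [KK86], [B97]. The $S$-module $A'$ is free, with basis the classes of the opposite Schubert varieties. Restriction to the fixed points embeds $A'$ in $\mathrm{Fun}(W,S)$ and identifies $A'\otimes_SQ$ with $\mathrm{Fun}(W,Q)$.

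Under this embedding $c_1^T(L_\lambda)$ is the function $w\mapsto w\lambda$. The class of the point $B$ vanishes at every $w\ne1$ and takes the value $\pm\prod_{\beta>0}\beta$ at $w=1$.

Pushing forward and pulling back along the $i$-th $\mathbf P^1$-fibration of $\mathcal B$ is the operator
$$(D_if)(w)=\frac{f(ws_i)-f(w)}{w\alpha_i}.$$
For reduced words, the functionals $f\mapsto(D_{i_1}\cdots D_{i_n}f)(1)$ are the integrals over the Schubert varieties. They are thus the coordinates with respect to the basis above. Hence

(a) *a function $f:W\to Q$ lies in $A'$ if and only if $(D_{i_1}\cdots D_{i_n}f)(1)\in S$ for all sequences $i_1,\dots,i_n$ in $I$, including the empty one.*

**Lemma 1.5.** *We have $A\subset A'$.*

The point $\gamma_1=(h,1,h)$ is defined over $S$, so $f(1)\in S$ for all $f\in A$. By 1.4(a) it is enough to show that $D_iA\subset A$.

Write $\alpha=\alpha_i$. For $j\ne i$ the vector $e_j$ is fixed by $x_{-\alpha}$. Hence for $h''\in\mathfrak t(R)$ and $y\in R$ we have
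$$\mathrm{Ad}(x_{-\alpha}(y))(e+h'')=e+h''-y\alpha^\vee+(y\,\alpha(h'')-y^2)f_\alpha.$$
Take $h''=s_ih'$ and $y=\alpha(h'')=-\alpha(h')$. The right side is then $e+h'$. So the formula
$$\tau_i(h,u,h')=(h,\ u\,x_{-\alpha}(-\alpha(h')),\ s_ih')$$
defines a morphism $\tau_i:\Gamma\to\Gamma$. It sends $\gamma_w$ to $\gamma_{ws_i}$.

On the closed subscheme $\alpha(h')=0$ the morphism $\tau_i$ is the identity. Hence for $f\in A$ we have $\tau_i^*f-f=\alpha(h')g$ with $g\in A$. Evaluating at $\gamma_w$ and using 1.3(a), we find $g=D_if$. ∎

**Lemma 1.6.** *The equivariant class of the point $B$ lies in $A$.*

Each $F_\beta$ vanishes at $u=1$. So we can write $F_\beta=\sum_\gamma a_{\beta\gamma}y_\gamma$ with homogeneous $a_{\beta\gamma}\in S[y]$. Let $\delta\in A$ be the image of $\det(a_{\beta\gamma})$.

By Cramer's rule, $\delta y_\gamma=0$ in $A$ for all $\gamma$. For $w\ne1$ we have $u_w\neq1$, and therefore $\delta(w)=0$.

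The part of $\mathrm{Ad}(u^{-1})(e+h)$ which is linear in $y$ is $-\sum_\gamma y_\gamma[f_\gamma,e+h]$. Hence at $y=0$ we have $a_{\beta\beta}=-\beta$, and for $\gamma\ne\beta$ we have $a_{\beta\gamma}=0$ unless $\mathrm{ht}(\gamma)=\mathrm{ht}(\beta)+1$. This matrix is triangular, so $\delta(1)=\pm\prod_{\beta>0}\beta$. By 1.4, $\pm\delta$ is the class of the point $B$. ∎

**Proposition 1.7.** *We have $A=A'$.*

Let $k=\mathbf F_p$. The inclusion 1.5 induces a homomorphism of graded algebras
$$A\otimes_Sk\to A'\otimes_Sk=CH^*(\mathcal B)\otimes k.$$
By 1.6 it is nonzero in degree $\nu$. By 1.2 its kernel does not contain the socle. Every nonzero ideal contains the socle, so the map is injective. Both sides have dimension $|W|$, so it is bijective.

This holds for all $p$. Hence $A/XA\to CH^*(\math{B})$ is onto, and $A=A'$ by the graded Nakayama lemma. ∎

**Theorem 1.8.** *The equality $A=A'$ induces an isomorphism of graded Hopf algebras $\mathcal O(Z)\cong CH^*(G)$.*

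Since $G/T\to\mathcal B$ is an affine space bundle, we have $A'=CH^*_{T\times T}(G)$. The forgetful map $A'\to CH^*(G)$ is onto, and its kernel is generated by the characters of the two tori [B97, 2.3]. By 1.3(a) and 1.4, this kernel is generated by the functions $\lambda(h)$ and $\lambda(h')$, $\lambda\in X$. These generate the ideal of $Z$ in $\Gamma$. This gives an isomorphism of graded rings.

We now compare the coproducts. Let $f\in A$. Choose $f'_n,f''_n\in A$ such that $f(\gamma\gamma')=\sum_nf'_n(\gamma)f''_n(\gamma')$ on the scheme of composable pairs. By 1.3(b) we have

(a) $f(ww')=\sum_nf'_n(w)\cdot w(f''_n(w'))$.

Let $T^3$ act on $G\times G$ by $(g,g')\mapsto(t_0gt_1^{-1},t_1g't_2^{-1})$. Let $m,p_1,p_2:G\times G\to G$ be the product and the two projections. We have
$$CH^*_{T^3}(G\times G)=CH^*_T(G\times^B\mathcal B).$$
Since $G\times^B\mathcal B\cong\mathcal B\times\mathcal B$, a class in this ring is determined by its restrictions to the fixed points $[\dot w,\dot w']$.

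At such a point the classes $m^*f$, $p_1^*f'_n$, $p_2^*f''_n$ restrict to $f(ww')$, $f'_n(w)$, $w(f''_n(w'))$. So (a) gives
$$m^*f=\sum_np_1^*f'_n\cdot p_2^*f''_n.$$
We now forget the action of $T^3$ and use $CH^*(G\times G)=CH^*(G)\otimes CH^*(G)$. We find that the coproduct of $CH^*(G)$ is given by the group law of $Z$. ∎

## 2. The Springer map

**2.1.** Let $Z_G(e)$ and $Z_B(e)$ be the scheme-theoretic centralizers of $e$ in $G$ and $B$. We show:

(a) *Multiplication gives an isomorphism of schemes $Z\times Z_B(e)\to Z_G(e)$ over $\mathbf Z$.*

Let $g\in Z_G(e)(R)$. Then $(0,gB)\in\mathcal Z(R)$. By 1.2 we can write uniquely $g=ub$ with $u\in U^-(R)$, $b\in B(R)$. The element $\mathrm{Ad}(u^{-1})e=\mathrm{Ad}(b)e$ lies in $(e+\mathfrak b^-)\cap\mathfrak n=\{e\}$. Thus $u$ and $b$ both centralize $e$, which proves (a).

In particular, by 1.8, $Z_G(e)/Z_B(e)\cong\mathrm{Spec}\,CH^*(G)$.

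**2.2.** Let $\pi:G\times^B\mathfrak n\to\mathfrak g$ be the Springer map. Its scheme-theoretic fibre over $e$ consists of the points $gB$ with $\mathrm{Ad}(g^{-1})e\in\mathfrak n$. Under 1.2 this is the subscheme $h=h'=0$ of $\Gamma$. Hence

(a) $\pi^{-1}(e)\cong Z\cong\mathrm{Spec}\,CH^*(G)$ *over* $\mathbf Z$.

**Theorem 2.3.** *Let $k$ be algebraically closed of characteristic $p$, and let $\mathcal N$ be the reduced variety of nilpotent elements of $\mathfrak g_k$. Then $\pi:G_k\times^{B_k}\mathfrak n_k\to\mathcal N$ is generically finite and purely inseparable of degree $d_p$. It is birational if and only if $p$ is not a torsion prime of $G$.*

The $B_k$-orbit of $e$ is dense in $\mathfrak n_k$. This is proved in [S66] for good $p$ and in [Ke87] for bad $p$. Hence the $G_k$-orbit $O$ of $e$ is open and dense in $\mathcal N$.

By generic flatness and equivariance, $\pi$ is flat over $O$. By 2.2(a), each closed fibre over $O$ has length $d_p$. It has a single point, since $CH^*(G)\otimes k$ is a local ring. As $\pi$ is proper, it is finite and flat of degree $d_p$ over $O$, with separable degree $1$. ∎

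**2.4.** Let $\overline{\mathcal N}$ be the closure in $\mathfrak g$ of the nilpotent variety of $\mathfrak g_{\mathbf Q}$. The map $\pi:G\times^B\mathfrak n\to\overline{\mathcal N}$ is proper and birational. Pushing forward the divisor of $p$ and using 2.3, we obtain:

(a) *The fibre of $\overline{\mathcal N}$ at $p$ has multiplicity $d_p$ at its generic point.*

## 3. Examples

**3.1.** The differential at $1$ of $u\mapsto\mathrm{Ad}(u)e-e$ is $-\mathrm{ad}(e)$. Hence 1.8 implies:

(a) *For $i\ge1$, the group of indecomposables of $CH^*(G)$ in degree $i$ is the cokernel of the transpose of $\mathrm{ad}(e):\mathfrak g_{-i}\to\mathfrak g_{1-i}$.*

This explains why the elementary divisors computed in [S66] match the degrees of the generators in [K85].

**3.2.** Assume that $G$ is semisimple of rank one. By the formula in 1.5, $Z$ is defined by $y\alpha^\vee=0$ and $y^2=0$. We obtain $\mathbf Z$ for $SL_2$, and $\mathbf Z[y]/(2y,y^2)$ for $PGL_2$.

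**3.3.** Assume that $G$ is of type $G_2$. The map in 3.1(a) is a split injection for $i=1,2,4,5$, and it is multiplication by $\pm2$ for $i=3$. So $CH^*(G)$ has one generator, of degree $3$ and order $2$. In particular the Springer map is birational in characteristic $3$, although $3$ is a bad prime.

**3.4.** Combining 2.3 with the tables of [K85] gives the following degrees of the Springer map. The exceptional groups are taken simply connected. At the primes not listed the degree is $1$.

| $G$ | $p=2$ | $p=3$ | $p=5$ |
|---|---|---|---|
| $SO_{2m+1}$ | $2^m$ | $1$ | $1$ |
| $G_2$ | $2$ | $1$ | $1$ |
| $F_4,\ E_6$ | $2$ | $3$ | $1$ |
| $E_7$ | $8$ | $3$ | $1$ |
| $E_8$ | $128$ | $9$ | $5$ |

## 4. An application to torsors

**4.1.** We fix $p$ and write $Ch=CH/p$. Let $C\subset Ch^*(\mathcal B)$ be the subring generated by the classes $c_1(L_\lambda)$. Lifts of a basis of $Ch^*(G)$ generate $Ch^*(\mathcal B)$ as a $C$-module. Hence

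(a) $\dim C\ge|W|/d_p$.

For a $G$-torsor $E$ over a field, let $\overline{Ch}(E/B)\subset Ch^*(\mathcal B)$ be the image of $Ch^*(E/B)$ under extension to a splitting field. It contains $C$, with equality for a generic torsor [KM06]. When $\overline{Ch}(E/B)=C$, the $J$-invariant of $E$ at $p$, as defined in [PSZ08], takes its largest possible value.

Let $\mathbf h$ be the largest Coxeter number of a simple factor of $G$, and let $p^a$ be the least power of $p$ with $p^a\ge\mathbf h$.

**4.2.** In 4.2–4.4 we work over $k=\overline{\mathbf F}_p$. The elements $e^{[p]^i}\in\mathfrak g_{p^i}$, $i\geq0$, span an abelian restricted Lie algebra. Let $\mathcal E\subset U$ be the corresponding subgroup scheme of height one. Since $\mathfrak g_j=0$ for $j\ge\mathbf h$, the order of $\mathcal E$ divides $p^a$.

The group scheme $Z=Z_k$ has order $d_p$ by 1.8. It centralizes $e$, hence also $\mathcal E$. So $M=Z\times\mathcal E$ is a finite subgroup scheme of $G$.

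We choose a representation $V$ of $M$ and an $M$-stable open subset $V^\circ$ on which $M$ acts freely, with complement of codimension at least $\nu+3$. Let $Y=\mathcal B\times V^\circ$ and let $q:Y\to\overline Y=Y/M$ be the quotient map. The variety $\overline Y$ is smooth. For $j\le\nu$ we have
$$q^*:Ch^j(\overline Y)\to Ch^j(Y)=Ch^j(\mathcal B).$$

**Lemma 4.3.** *The image of $q^*$ in $Ch^*(\mathcal B)$ has dimension at most $|W|/d_p$.*

For a smooth $M$-variety $P$, let $\xi$ be the vector field defined by $e\in\mathrm{Lie}(M)$. Let $K_j(P)$ be the complex
$$\Omega^j_P\to\Omega^{j-1}_P\to\dots\to\mathcal O_P,$$
placed in degrees $-j,\dots,0$, with differential the contraction by $\xi$. Since $Z$ preserves $\xi$, it acts on the hypercohomology of $K_j(P)$.

First take $P=\mathcal B$. The zero scheme $\mathcal Z_0$ of $\xi$ is the fibre of $\mathcal Z$ over $h=0$. By 1.2 and 1.3 it has length $|W|$ and lies in the big cell. There $Z$ acts by left translation, hence freely. Therefore

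(a) $\dim\mathcal O(\mathcal Z_0)^Z=|W|/d_p$.

The complex $K_\nu(\mathcal B)$ is the Koszul resolution of $\mathcal O_{\mathcal Z_0}$. We have $H^i(\mathcal B,\Omega^j)=0$ for $i\ne j$, by [J03, II.6.18]. Hence the spaces $\mathcal F_j=\mathbb H^0(K_j(\mathcal B))$ form an increasing filtration of $\mathcal O(\mathcal Z_0)$ by $Z$-submodules, and
$$\mathcal F_j/\mathcal F_{j-1}=H^j(\mathcal B,\Omega^j).$$

We use the cycle class in Hodge cohomology, which is compatible with products and pullbacks [Sr93]. The map $Ch^j(\mathcal B)\otimes k\to H^j(\mathcal B,\Omega^j)$ is injective, because the intersection pairing on $CH^*(\mathcal B)$ is unimodular.

Let $x\in Ch^j(\overline Y)$. Forms pulled back by $q$ are killed by contraction with $\xi$. So pullback gives a map of complexes $q^{-1}\Omega^j_{\overline Y}[j]\to K_j(Y)$. Applying it to the cycle class of $x$, we obtain an element $\tilde x\in\mathbb H^0(K_j(Y))$. Its image in $H^j(Y,\Omega^j)$ is the cycle class of $q^*x$.

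The construction of $\tilde x$ commutes with base change to any $k$-algebra $R$, and $q\circ z=q$ for all $z\in Z(R)$. Hence $\tilde x$ is invariant under the group scheme $Z$.

By our assumption on the codimension, $\mathbb H^0(K_j(Y))=\mathbb H^0(K_j(\mathcal B\times V))$. We can therefore restrict $\tilde x$ to $\mathcal B\times\{0\}$. The result is an element of $\mathcal F_j^Z$ whose image in $\mathcal F_j/\mathcal F_{j-1}$ is the cycle class of $q^*x\in Ch^j(\mathcal B)$.

Thus the image of $q^*$ in degree $j$ has dimension at most $\dim\mathcal F_j^Z-\dim\mathcal F_{j-1}^Z$. Summing over $j$ and using (a), we obtain the lemma. ∎

**4.4.** Let $K$ be the function field of $V^\circ/M$. Let $E_0$ be the generic fibre of the $M$-torsor $V^\circ\to V^\circ/M$, and let $E$ be the induced $G$-torsor over $K$.

The variety $E/B$ is the generic fibre of $\overline Y\to V^\circ/M$. So $Ch^*(\overline Y)\to Ch^*(E/B)$ is onto. Its composite with extension to the splitting field $k(V)$ is $q^*$. By 4.3 and 4.1(a) we have

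(a) $\overline{Ch}(E/B)=C$.

Let $L$ be the function field of $V^\circ/Z$. It is purely inseparable over $K$, of degree the order of $\mathcal E$. Over $L$ the torsor $E_0$ is induced from $Z$, so $E_L$ is induced from $U^-$. Since $U^-$ is split unipotent, we have

(b) *$E_L$ is trivial, and $[L:K]$ divides $p^a$.*

**Theorem 4.5.** *There exist a field $F$ of characteristic $0$ and a $G$-torsor $E'$ over $F$ such that $\overline{Ch}(E'/B)=C$ and such that $E'$ is split by an extension of $F$ of degree dividing $p^a$.*

Let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $K$, and let $F$ be its fraction field. Since $G$ is smooth, $E$ lifts to a $G$-torsor $\widetilde E$ over $R$ by [SGA3, XXIV, 8.1]. We set $E'=\widetilde E_F$.

The extension $L/K$ is a tower of extensions obtained by adjoining $p$-th roots. Lifting their equations gives a complete discrete valuation ring $R'$ with residue field $L$. It is finite of degree $[L:K]$ over $R$ and has the same uniformizer. By 4.4(b) and Hensel's lemma, $\widetilde E$ is trivial over $R'$. So the fraction field of $R'$ splits $E'$.

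The specialization map $Ch^*(E'/B)\to Ch^*(E/B)$ of [F98, 20.3] commutes with extension to $R'$. Over $R'$ it is the identity of $Ch^*(\mathcal B)$. Hence
$$C\subset\overline{Ch}(E'/B)\subset\overline{Ch}(E/B)=C.\qquad∎$$
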